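\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amsfonts,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{lem}[theorem]{Lemma}
\numberwithin{equation}{section}

\let\leq\leqslant
\let\geq\geqslant
\newcommand{\C}{{\mathbb C}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\HH}{{\mathbb H}}
\newcommand{\Wr}{\operatorname{Wr}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\Res}{\operatorname{Res}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\ol}{\overline}
\newcommand{\al}{\alpha}
\newcommand{\ga}{\gamma}
\newcommand{\la}{\lambda}
\newcommand{\ep}{\varepsilon}

\begin{document}

\title[The B. and M. Shapiro conjecture in a half-plane]
{The B. and M. Shapiro conjecture in a half-plane
and the Hermite--Biehler theorem}
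\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We extend the B. and M. Shapiro conjecture, proved by Mukhin, Tarasov and
Varchenko, from the real line to a half-plane. Let $V$ be an
$(r+1)$-dimensional space of complex polynomials whose Wronskian has no roots
in the upper half-plane. We prove that the real part of a polynomial from $V$
either is zero or has no non-real roots of multiplicity greater than $r$.
We also prove that an explicit density, which vanishes identically only for
real spaces, has total mass $\pi$ times the number of non-real roots of the
Wronskian. The case of no non-real roots is the Shapiro conjecture.
For an arbitrary Wronskian we obtain a sharp inequality of the same kind.

The proof uses the maximum principle. It rests on the fact that the matrix
comparing the jets of $V$ with the jets of the conjugate space has derivative
of rank at most one.

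In Appendix A, we prove a converse statement and treat quasi-exponentials.
In Appendix B, we disprove two natural strengthenings of our results.
\end{abstract}

\maketitle

\section{Wronskians with roots in a half-plane}

\subsection{Statement of the result}
Let $r\geq0$ and $k=r+1$. Consider a $k$-dimensional subspace $V\subset\C[x]$
with basis $f_1,\dots,f_k$. Its {\it Wronskian} $W=\Wr(f_1,\dots,f_k)$ is
determined by $V$ up to a constant factor. Roots of $W$ are counted with
multiplicities. A point $z\in\C$ is called {\it regular} if $W(z)\neq0$.
Let $D$ be {\it the fundamental differential operator} of $V$, that is, the
monic operator of order $k$ with kernel $V$. Let $\HH=\{\Im z>0\}$.

For a function $f$, set
$$
f^*(x)=\ol{f(\bar x)}\,,\qquad \Re f=\frac{f+f^*}2\,,\qquad
\Im f=\frac{f-f^*}{2i}\,.
$$
On polynomials these operations act coefficientwise. The space $V$ is
{\it real} if $V^*=V$, or equivalently, if it is spanned by real polynomials.

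For a regular point $z$, let $G_z\in V$ be the polynomial with
$$
G_z(z)=\dots=G_z^{(r-1)}(z)=0\,,\qquad G_z^{(r)}(z)=1\,.
$$
Apply $D$ to the conjugate polynomial $G_z^*$ and set
$$
K(z)\ =\ (DG_z^*)(z)\,.
$$
We call $K$ {\it the reality defect} of $V$. It vanishes identically if and
only if $V$ is real, see Lemma \ref{defect}.

\begin{theorem}\label{main}
Assume that $W$ has no roots in $\HH$. Let $m$ be the number of its non-real
roots.
\begin{enumerate}
\item[(i)] For every $f\in V$, the polynomial $\Re f$ either is zero or has no
non-real roots of multiplicity greater than $r$.
\item[(ii)] With $dA$ denoting the area element, we have
$$
\int_\HH|K|^2\,dA\ =\ \pi m\,.
$$
\end{enumerate}
\end{theorem}

For $m=0$, part (ii) says that a space whose Wronskian has only real roots is
real. This is the B. and M. Shapiro conjecture, proved in \cite{EG} for $r=1$
and in \cite{MTV1} for all $r$. A topological proof is given in \cite{LP}.
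The theorem of \cite{MTV1} was extended to quasi-exponentials in \cite{MTV2},
and strengthened to positivity of Pl\"ucker coordinates in \cite{KP, KMT}.
In these statements all roots of $W$ are real. For real Wronskians with
non-real roots, lower bounds for the number of real spaces are found in
\cite{MT}. We use none of these results, and we know of no earlier half-plane
version of the conjecture for $r\geq1$.

For $r=0$, part (i) is the classical Hermite--Biehler theorem on reality of the
roots of $\Re f$, see \cite[Section 6.3]{RS}, and part (ii) is the area formula
for the Blaschke product $f^*/f$.

The number $r$ in part (i) cannot be lowered. If $V\cap V^*=0$, then the
polynomials $\Re f$ form a real space of dimension $2r+2$, so a nonzero one
vanishes to order $r$ at any prescribed non-real point. If $W$ is allowed a
single root in $\HH$, then no bound on the multiplicities remains, see
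Theorem \ref{one root}.

\subsection{Parametrized rational curves with ramification points in a disc}
Let $\phi=(f_1:\dots:f_k)$ be a rational curve of degree $d$ in
$\C\mathbb P^r$ which does not lie in a hyperplane. Here $f_1,\dots,f_k$ are
polynomials of degree at most $d$ without common roots. {\it The ramification
points} of $\phi$ are the roots of $W$ considered as a binary form of degree
$k(d-r)$.

\begin{theorem}\label{curves}
Let $d\geq 2r+1$. Assume that all ramification points of $\phi$ lie in an open
disc of $\C\mathbb P^1$ bounded by a circle $C$. Choose the coordinate $x$ so
that the disc is the lower half-plane. Then the real curve
$$
(\Re f_1:\dots:\Re f_k:\Im f_1:\dots:\Im f_k)
$$
in $\C\mathbb P^{2r+1}$ has no ramification points on $C$. In particular, no
hyperplane cuts out on $\phi$ a divisor symmetric with respect to $C$.
\end{theorem}

For example, if a fiber of a rational function of degree at least three is
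symmetric with respect to a circle, multiplicities included, then each of the
two closed discs bounded by the circle contains a critical point.

\subsection{Wronskians with roots in both half-planes}
Write $f\equiv_z g$ if $f-g$ vanishes at $z$ to order at least $k$. If $z$ is
regular, then every function holomorphic at $z$ is congruent to a unique
element of $V$. Define {\it the conjugation operator} $A_z:V\to V$ by
$$
A_zf\ \equiv_z\ f^*\,.
$$
This operator is antilinear, and $A_z^2$ is linear. On the subspace
$V_0=V\cap V^*$ we have $A_zf=f^*$. Hence $A_z$ induces an operator
$\tilde A_z$ on $V/V_0$.

{\it The exponents} of $V$ at a point $z$ are the numbers $\ord_zf$ for nonzero
$f\in V$. The other nonnegative integers are called {\it the gaps} at $z$.
We say that $V$ is {\it admissible} if for every $z\in\HH$,
\begin{equation}\label{adm}
\ord_zf>\ga\ \Longrightarrow\ \ord_{\bar z}f>\ga
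\qquad\text{for all $f\in V$ and all gaps $\ga$ at $z$.}
\end{equation}
At a regular point this condition is empty. At a simple root of $W$ it says
that the polynomial of $V$ vanishing to order $k$ at $z$ also vanishes to order
at least $k$ at $\bar z$.

\begin{theorem}\label{general}
Let $V$ be admissible. Let $m_+$ and $m_-$ be the numbers of roots of $W$ in the
open upper and lower half-planes.
\begin{enumerate}
\item[(i)] We have $\int_\HH|K|^2\,dA=\pi(m_--m_+)$.
\item[(ii)] For every regular $z\in\HH$, we have $\tr A_z^2\leq k$ and
\begin{align*}
\det(1+sA_z^2)\ &\leq\ (1+s)^k\qquad\text{for }\ s\geq0\,,\\
\det(1+sA_z^2)\ &\geq\ (1+s)^k\qquad\text{for }\ {-1}\leq s\leq0\,.
\end{align*}
\item[(iii)] For every regular $z\in\HH$, we have $\det(1-\tilde A_z^2)>0$.
\end{enumerate}
\end{theorem}

Theorem \ref{converse} gives a converse to part (ii). Part (i) implies the
following reality criterion.

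\begin{cor}\label{criterion}
If $V$ is admissible, then $m_+\leq m_-$. Equality holds if and only if $V$ is
real.
\end{cor}

Thus a rational function is real up to a M\"obius transformation if its
critical divisor is invariant under conjugation and conjugate critical points
have equal critical values. This special case is stated, for curves of any
genus, in the preprint \cite{N}.

Our last theorem has no assumptions on $V$. Let $s$ be real and let $z$ be a
regular point at which $1+sA_z^2$ is invertible. Set
$$
K_s(z)=(Dg^*)(z)\,,\qquad\text{where}\quad g=(1+sA_z^2)^{-1}G_z\,.
$$
Then $K_0=K$. For $s>-1$, the function $K_s$ is defined almost everywhere.

\begin{theorem}\label{arbitrary}
Let $V$ be arbitrary and let $m$ be the number of non-real roots of $W$. Then
$$
\int_\C|K_1|^2\,dA\ \leq\ \pi m\,.
$$
The integral is zero if and only if $V$ is real. The bound is attained for all
$r$ and $m$.
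\end{theorem}

\subsection{Reduction of Theorem \ref{main} to Theorem \ref{general}}
If $W$ has no roots in $\HH$, then $V$ is admissible, $m_+=0$ and $m_-=m$.
This gives part (ii) of Theorem \ref{main}.

Suppose that $\Re f$ vanishes to order at least $k$ at a non-real point $z$.
Since $\Re f$ is real, we may take $z\in\HH$. Then $A_zf=-f$ and $A_z^2f=f$.
By part (iii) of Theorem \ref{general}, we have $f\in V_0$. Hence
$f^*=A_zf=-f$, that is, $\Re f=0$. This gives part (i).

\subsection{Structure of the paper}
In Section \ref{sec operators}, we compute the Laplacian of
$\log\det(1+sA_z^2)$ and study the determinant near the roots of $W$.
In Section \ref{sec proofs}, we prove Theorems \ref{general}, \ref{curves} and
\ref{arbitrary}. Appendix A contains the converse statement and the extension
to quasi-exponentials. Appendix B contains two counterexamples.

Two special cases of the formula for the Laplacian have known counterparts.
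The formula for $\tr A_z^2$ expresses the trace of the product of a rank one
matrix and its conjugate as a square. Dimakis and Wentworth \cite{DW} use the
same observation, and a nondegeneracy argument like that of Lemma \ref{defect}
for $s=0$, to prove that opers with real monodromy are isolated. For $s=1$, the
determinant is that of a quaternionic matrix, and the count in the proof of
Theorem \ref{arbitrary} is a form of the quaternionic Pl\"ucker formula of
\cite{FLPP}.

\section{Conjugation operators}\label{sec operators}

\subsection{The matrix of the conjugation operator}
Let $\Phi$ be the matrix with entries $f_j^{(l)}$, rows $l=0,\dots,r$ and
columns $j=1,\dots,k$. Set
$$
\Theta\ =\ \Phi^{-1}\Phi^*\,.
$$
Here and below the star and the bar act on matrices entrywise, without
transposition. We have $A_zf_j=\sum_l\Theta_{lj}(z)f_l$, and the matrix of
$A_z^2$ is $\Theta(z)\ol{\Theta(z)}$. Moreover, $\det\Theta=W^*/W$ and
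$\Theta^*=\Theta^{-1}$. In particular,
\begin{equation}\label{boundary}
A_t^2=1\qquad\text{for regular }t\in\R\,.
\end{equation}

Let $a(z)$ be the column of coordinates of $G_z$, that is, the last column of
$\Phi(z)^{-1}$. Let $b$ be the column with entries $Df_1^*,\dots,Df_k^*$. Then
\begin{equation}\label{Ks}
K_s\ =\ b^T(1+s\ol\Theta\Theta)^{-1}\,\bar a\,.
\end{equation}

\begin{lem}\label{rank one}
We have $\Theta'=ab^T$.
\end{lem}

\begin{proof}
Differentiating $\Phi\Theta=\Phi^*$ gives $\Phi\Theta'=(\Phi^*)'-\Phi'\Theta$.
The $(l,j)$ entry of the right side at $z$ is $(f_j^*-A_zf_j)^{(l+1)}(z)$.
It is zero for $l<r$. For $l=r$ it equals
$\bigl(D(f_j^*-A_zf_j)\bigr)(z)=(Df_j^*)(z)$.
\end{proof}

\begin{lem}\label{defect}
Let $s>-1$. If $V$ is real, then $K_s=0$. Otherwise $K_s$ does not vanish
identically on any nonempty open set.
\end{lem}

\begin{proof}
The space $V$ is real if and only if $b=0$. This gives the first statement.
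Let $b\neq0$. We have $K_s(z)=\kappa_s(z,\bar z)$ for the rational function
$$
\kappa_s(z,w)=b(z)^T\bigl(1+sM(z,w)\bigr)^{-1}a^*(w)\,,\qquad
M(z,w)=\Theta(w)^{-1}\Theta(z)\,.
$$
It suffices to show that $\kappa_s\neq0$.

Let $a_0,\dots,a_r=a$ be the columns of $\Phi^{-1}$. Since $\Phi'\Phi^{-1}$ is a
companion matrix, $a_l'+a_{l-1}$ is a multiple of $a_r$ for $l=1,\dots,r$.
Hence a constant row annihilating $a$ annihilates all columns of $\Phi^{-1}$,
and so is zero. Thus the entries of $a$ are linearly independent over $\C$,
and $\kappa_0\neq0$.

Let $\nu$ be the order of vanishing of $\kappa_0$ along the diagonal $z=w$.
Near a generic point of the diagonal, Lemma \ref{rank one} gives
$$
(M-1)\,a^*(w)\ =\ \Theta(w)^{-1}\int_w^za(t)\,\kappa_0(t,w)\,dt\ =\
O\bigl((z-w)^{\nu+1}\bigr).
$$
Therefore $\kappa_s=\kappa_0/(1+s)+O((z-w)^{\nu+1})$, which is not zero.
\end{proof}

\subsection{The characteristic polynomial}
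For real $s$ and regular $z$, set
$$
\Psi_s(z)=\det(1+sA_z^2)\,,\qquad u(z)=\tr A_z^2\,.
$$
These functions are real, because $\Theta\ol\Theta$ and $\ol\Theta\Theta$ have
the same characteristic polynomial. Factoring out $\Phi(z)$ and
$\ol{\Phi(z)}=\Phi^*(\bar z)$ from the block rows, we see that
\begin{equation}\label{block}
|W(z)|^2\,\Psi_s(z)\ =\ \det
\begin{pmatrix}\Phi(z)&\Phi^*(z)\\ -s\,\Phi(\bar z)&\Phi^*(\bar z)\end{pmatrix}.
\end{equation}
Put $s=-1$ and $z=t+iy$ in this formula, and expand the lower rows by Taylor's
formula at $z$. As $y\to0$, we obtain
\begin{equation}\label{confluent}
|W(z)|^2\,\Psi_{-1}(z)=y^{k^2}\Bigl(c_k
\Wr(\Re f_1,\dots,\Re f_k,\Im f_1,\dots,\Im f_k)(t)+O(y)\Bigr),
\end{equation}
where $c_k=(-2i)^{k^2+k}\prod_{l=0}^r l!/(k+l)!$ is a nonzero real number.
This computation applies to any linearly independent functions
$f_1,\dots,f_k$ holomorphic at $t$.

\begin{lem}\label{nonneg}
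If $s\geq0$, then $\Psi_s\geq0$.
\end{lem}

\begin{proof}
The number $\Psi_s$ is the determinant of the operator
$(\xi,\eta)\mapsto(\xi+\sqrt s\,\Theta\eta,\ \eta-\sqrt s\,\ol\Theta\xi)$ on
$\C^{2k}$. This operator commutes with the antilinear map
$(\xi,\eta)\mapsto(\bar\eta,-\bar\xi)$, whose square is $-1$. Hence its non-real
eigenvalues form conjugate pairs and its real eigenvalues have even
multiplicities.
\end{proof}

\begin{lem}\label{laplace}
At regular points, $\Delta u=4|K|^2$. At regular points where $\Psi_s>0$,
$$
\Delta\log\Psi_s\ =\ 4s\,|K_s|^2\,.
$$
\end{lem}

\begin{proof}
We have $\Delta=4\partial\bar\partial$. By Lemma \ref{rank one},
$\partial\bar\partial u=\tr(ab^T\bar a\bar b^T)=|b^T\bar a|^2$.

Set $X=(1+s\Theta\ol\Theta)^{-1}$. Then
$\partial\log\Psi_s=s\,b^T\ol\Theta Xa$ and
$\bar\partial X=-sX\Theta\bar a\bar b^TX$. Since $a$ and $b$ are holomorphic,
$$
\bar\partial\partial\log\Psi_s\ =\
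s\,\bigl(b^T(1-s\ol\Theta X\Theta)\,\bar a\bigr)\,(\bar b^TXa)\,.
$$
It remains to use \eqref{Ks} and the identity
$1-s\ol\Theta X\Theta=(1+s\ol\Theta\Theta)^{-1}=\ol X$.
\end{proof}

\subsection{Behavior at the roots of the Wronskian and at infinity}
Fix $z_0\in\C$ and let $\zeta$ be the coordinate centered at $z_0$. Let
$\al_1,\dots,\al_k$ be the exponents at $z_0$. Choose the basis so that
$f_l=\zeta^{\al_l}+\dots$\,. Let $g=c\,\zeta^\ga+O(\zeta^{\ga+1})$ be
holomorphic at $z_0$, and write $g\equiv_z\sum_l\theta_l(z)f_l$ for $z$ near
$z_0$. The coefficient of a Wronskian of monomials is the Vandermonde
determinant of their degrees. Hence Cramer's rule gives
\begin{equation}\label{cramer}
\theta_l\ =\ c\,L_l(\ga)\,\zeta^{\ga-\al_l}+O(\zeta^{\ga-\al_l+1})\,,\qquad
L_l(\ga)=\prod_{j\neq l}\frac{\ga-\al_j}{\al_l-\al_j}\,.
\end{equation}

\begin{lem}\label{local}
Assume that \eqref{adm} holds at $z_0$. Then the coefficients of $\Psi_s$, as a
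polynomial in $s$, extend continuously to $z_0$ and have bounded gradients in a
punctured neighborhood of $z_0$.

For any $V$, this conclusion holds at every real point, and also at $\infty$ in
the coordinate $-1/z$. On $\R\cup\{\infty\}$ we have $\Psi_s=(1+s)^k$.
\end{lem}

\begin{proof}
Let $w_j$ be the least gap greater than $\al_j$. By \eqref{adm}, the number
$\ord_{z_0}f_j^*=\ord_{\bar z_0}f_j$ exceeds all gaps smaller than $\al_j$.
Hence there are constants $c_{lj}$, equal to zero unless $w_l=w_j$, such that
$f_j^*-\sum_lc_{lj}f_l$ has order at least $w_j$ at $z_0$. By \eqref{cramer},
\begin{equation}\label{good}
\Theta_{lj}\ =\ c_{lj}+O(\zeta^{w_j-\al_l})\,.
\end{equation}
Since $\al_l<w_l$, we can write $\Theta_{lj}=c_{lj}+\zeta^{w_j-w_l+1}h_{lj}$ with
$h_{lj}$ holomorphic at $z_0$. The function $\Psi_s$ does not change if $\Theta$
is conjugated by a real diagonal matrix. So we may replace $\Theta_{lj}$ by
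$$
|\zeta|^{w_l-w_j}\,\Theta_{lj}\ =\
c_{lj}+\zeta\,(\zeta/|\zeta|)^{w_j-w_l}\,h_{lj}\,.
$$
These functions are continuous at $z_0$ and have bounded gradients. This proves
the first statement.

At a real point, \eqref{adm} is a tautology. For large $d$, the transformation
$f(x)\mapsto x^df(-1/x)$ sends $V$ to a space of polynomials, commutes with the
star, and turns congruences at $z$ into congruences at $-1/z$. It reduces the
case of $\infty$ to the case of $0$. The last statement follows from
\eqref{boundary} by continuity.
\end{proof}

\section{The maximum principle}\label{sec proofs}

Let $\ol\HH$ be the closure of $\HH$ in $\C\mathbb P^1$. We will use the fact
that an isolated singularity of a subharmonic function is removable if the
function is bounded above near it.

\subsection{Proof of part (i) of Theorem \ref{general}}
Let $z_1,\dots,z_n$ be the roots of $W$, and write $z=t+iy$. At a regular real
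point, \eqref{boundary} gives
$$
\partial u=\tr(\Theta'\Theta^{-1})=\frac{(W^*)'}{W^*}-\frac{W'}W
=-2i\sum_{j=1}^n\frac{\Im z_j}{|t-z_j|^2}\,.
$$
Since $\partial u=(u_t-iu_y)/2$, it follows that
\begin{equation}\label{normal}
u_y(t)\ =\ 4\sum_{j=1}^n\frac{\Im z_j}{|t-z_j|^2}\,.
\end{equation}
Remove from $\ol\HH$ small discs around $\infty$ and around the roots of $W$,
and apply Green's formula. By Lemma \ref{local}, the flux of $u$ through the
boundaries of these discs tends to zero with their radii. By Lemma
\ref{laplace},
$$
4\int_\HH|K|^2\,dA\ =\ -\int_\R u_y\,dt\ =\ 4\pi(m_--m_+)\,.
$$

\subsection{Proof of part (ii) of Theorem \ref{general}}\label{sec ii}
By Lemma \ref{local}, the function $\Psi_s(z)$ is continuous on
$\R\times\ol\HH$ and equals $(1+s)^k$ for $z$ on the boundary. If $s>0$, then
$\log\Psi_s$, with values in $[-\infty,\infty)$, is subharmonic in $\HH$ by
Lemmas \ref{nonneg} and \ref{laplace}. Hence $\Psi_s\leq(1+s)^k$.
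Differentiating at $s=0$ gives $u\leq k$.

Let $S$ be the set of $s\in(-1,0]$ such that $\Psi_s>0$ everywhere on $\ol\HH$.
It contains $0$ and is open in $(-1,0]$ by compactness. For $s\in S$, the
function $\log\Psi_s$ is superharmonic in $\HH$ by Lemma \ref{laplace}.
Therefore $\Psi_s\geq(1+s)^k$. This estimate shows that $S$ is closed in
$(-1,0]$. Thus $S=(-1,0]$, and the estimate holds on this interval. It extends
to $s=-1$ by continuity.

\subsection{Proof of part (iii) of Theorem \ref{general}}\label{sec iii}
Let $\ell=\dim V/V_0$. We may assume that $\ell>0$. Set
$\tilde\Psi_s(z)=\det(1+s\tilde A_z^2)$. Then
$\Psi_s=(1+s)^{k-\ell}\,\tilde\Psi_s$.

\begin{lem}\label{nonzero}
The function $\tilde\Psi_{-1}$ is not identically zero.
\end{lem}

\begin{proof}
Let $D_0$ be the fundamental operator of $V_0$, with $D_0=1$ if $V_0=0$. It has
order $k-\ell$ and commutes with the star. The space $V_1=D_0V$ is an
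$\ell$-dimensional space of rational functions. If $D_0f=D_0g^*$ with
$f,g\in V$, then $f-g^*\in V_0$, and so $f\in V_0$. Thus $V_1\cap V_1^*=0$.
This means that the real and imaginary parts of a basis of $V_1$ are $2\ell$
linearly independent functions. Their Wronskian is not zero.

For generic $z$, the operator $D_0$ sends functions vanishing to order at least
$k$ at $z$ to functions vanishing to order at least $\ell$. Hence it identifies
$\tilde A_z$ with the conjugation operator of $V_1$. The lemma follows from
\eqref{confluent} applied to $V_1$.
\end{proof}

Let $z_0\in\HH$ be regular. The function $\tilde\Psi_{-1}$ is real analytic on
the set of regular points. By Lemma \ref{nonzero}, there is a circle $C$
centered at $z_0$ on which $\tilde\Psi_{-1}$ is not identically zero, and which
bounds a closed disc of regular points of $\HH$. For $-1<s<0$, the function
$\tilde\Psi_s$ is positive in this disc and its logarithm is superharmonic.
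Hence $\log\tilde\Psi_s(z_0)$ is not less than the mean of $\log\tilde\Psi_s$
over $C$.

These means are bounded below as $s\to-1$. Indeed, the restrictions of
$\tilde\Psi_s$ to $C$ extend to holomorphic functions in a fixed annulus, and
these functions converge uniformly to a nonzero function. By the Hurwitz
theorem, for $s$ close to $-1$ each of them is the product of a monic polynomial
of fixed degree and a function whose modulus on $C$ exceeds a fixed positive
number. For any $c$, the mean of $\log|z-c|$ over $C$ is at least the logarithm
of the radius.

Consequently $\tilde\Psi_{-1}(z_0)>0$. This completes the proof of Theorems
\ref{general} and \ref{main}.

\subsection{Proof of Theorem \ref{curves}}
Consider the set $\Omega$ of tuples $(f_1,\dots,f_k)$ of polynomials of degree at
most $d$ whose Wronskian has the maximal degree $k(d-r)$ and has all roots in
the open lower half-plane. This set is open and contains the given tuple.
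Fix $t\in\R$. By Theorem \ref{general} and formula \eqref{confluent},
$$
c_k\Wr(\Re f_1,\dots,\Re f_k,\Im f_1,\dots,\Im f_k)(t)\ \geq\ 0
\qquad\text{on }\Omega\,.
$$
Since $d\geq2k-1$, the corresponding Wronski matrices fill an open set of real
$2k\times2k$ matrices. The determinant takes both signs near every singular
matrix. Hence the inequality is strict. The point $\infty$ is treated by the
substitution $x\mapsto-1/x$.

A symmetric hyperplane section would give a nonzero real polynomial in $V$,
and hence a linear relation between the polynomials $\Re f_j$, $\Im f_j$.
This is impossible, because their Wronskian is not zero.

\subsection{Proof of Theorem \ref{arbitrary}}
Let $z_1,\dots,z_m$ be the non-real roots of $W$. Set
$$
Q(z)\ =\ \Psi_1(z)\,\prod_{j=1}^m|z-z_j|^2\,.
$$
This function is nonnegative. It is continuous at non-real points by
\eqref{block}, and at real points by Lemma \ref{local}. By Lemma \ref{laplace},
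$\log Q$ is subharmonic in $\C$. By Lemma \ref{local},
$\log Q=2m\log|z|+O(1)$ at infinity. Jensen's formula shows that the positive
measure $\Delta\log Q$ has total mass $4\pi m$. On an open set whose complement
has zero area, this measure equals $4|K_1|^2dA$. This proves the inequality.
The reality criterion follows from Lemma \ref{defect}.

Finally, let $V$ be spanned by $1,x,\dots,x^{r-1}$ and $(x+i)^{m+r}$. Then
$Q=2^r(|z+i|^{2m}+|z-i|^{2m})$ is smooth and positive, so equality holds.

\section{Appendix A}

\subsection{Admissibility is necessary}

\begin{theorem}\label{converse}
The space $V$ is admissible if and only if, for every polynomial $h$ with all
roots in the open lower half-plane, the conjugation operators of the space $hV$
satisfy $\tr A_z^2\leq k$ at all regular $z\in\HH$.
\end{theorem}

\begin{proof}
If $V$ is admissible, then so is $hV$, and Theorem \ref{general} applies.

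Suppose that \eqref{adm} fails at $z_0\in\HH$. Any two flags have a common
adapted basis. So we may choose $f_j=\zeta^{\al_j}+\dots$ in such a way that the
numbers $\beta_j=\ord_{z_0}f_j^*$ are also distinct. Let $\ga_j$ be the greatest
gap smaller than $\al_j$, and put $\ga_j=-\infty$ if there is none. The failure
of \eqref{adm} means that $n=\max_j(\ga_j-\beta_j)$ is nonnegative.

Take $h=(x-\bar z_0)^n$, and let $\Theta$ be the matrix of $hV$ in the basis
$hf_1,\dots,hf_k$. Then $g_j\equiv_z\sum_l\Theta_{lj}(z)f_l$, where the function
$g_j=f_j^*h^*/h$ has order $\beta_j+n\geq\ga_j$ at $z_0$. If this order exceeds
$\ga_j$, then the $j$-th column of $\Theta$ has the form \eqref{good}; in this
case put $\delta_j=0$. Otherwise apply \eqref{cramer} and put
$\delta_j=\al_j-\ga_j>0$. We obtain $\Theta=\Theta_0+R$, where $\Theta_0$ is
constant and
$$
R_{lj}\ =\ \rho_{lj}\,\zeta^{\al_j-\al_l-\delta_j}
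+O(\zeta^{\al_j-\al_l-\delta_j+1})\,.
$$
If $\delta_j>0$, then $\rho_{jj}\neq0$, because $\ga_j$ is a gap.

Let $\delta=\max_j\delta_j>0$. Average $\tr\Theta\ol\Theta$ over the circle
$|\zeta|=\ep$. The terms containing $\Theta_0$ contribute a constant. For
$l\neq j$, the term of $R_{lj}\ol{R_{jl}}$ of size $\ep^{-2\delta}$ has zero
mean, since $\al_l\neq\al_j$. So the average equals
$$
\ep^{-2\delta}\sum_{\delta_j=\delta}|\rho_{jj}|^2+O(\ep^{1-2\delta})\,,
$$
and tends to $+\infty$ as $\ep\to0$.
\end{proof}

\subsection{Spaces of quasi-exponentials}
The definitions of Section 1 make sense for spaces of entire functions.

\begin{theorem}
Let $V$ have a basis $e^{\la_jx}p_j(x)$, $j=1,\dots,k$, where $p_j$ are
polynomials and $\Im\la_j\leq0$. Assume that $W$ has no roots in $\HH$. Then
parts {\rm(ii)} and {\rm(iii)} of Theorem \ref{general} and part {\rm(i)} of
Theorem \ref{main} hold for $V$. If all $\la_j$ and all roots of $W$ are real,
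then $V$ is real.
\end{theorem}

The last statement was proved in \cite{MTV2}.

\begin{proof}
Only the point $\infty$ needs a new argument. Let $E=\diag(e^{\la_jz})$. The
matrix $E\Theta\ol E{}^{-1}$ defines the same functions $\Psi_s$ as $\Theta$.
It is the product of a rational matrix and the matrix
$\diag(e^{\bar\la_j(z-\bar z)})$, which is bounded in $\HH$. Hence $\Psi_s$ grows
at most polynomially in $\HH$. The Phragm\'en--Lindel\"of principle gives
$0\leq\Psi_s\leq(1+s)^k$ for all $s\geq0$. So the coefficients of $\Psi_s$ are
bounded in $\HH$.

Now repeat Section \ref{sec ii}, defining $S$ by the condition
$\inf_\HH\Psi_s>0$. This is possible because the minimum principle for bounded
functions allows one exceptional boundary point. Section \ref{sec iii} and the
deduction of part (i) of Theorem \ref{main} apply with meromorphic functions in
place of rational ones.

If all $\la_j$ and all roots of $W$ are real, then $u_y=0$ on the real line, as
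in \eqref{normal}. The subharmonic function $u$ attains its maximum $k$ there.
By Hopf's lemma, $u$ is constant. Hence $K=0$ and $V$ is real.
\end{proof}

\section{Appendix B}

\subsection{One root in the upper half-plane}
For $r=0$, Hermite's theorem bounds the number of roots of $\Re f$ in $\HH$ by
the number of roots of $f$ in $\HH$. One might expect that $m_+$ bounds the
excess of the multiplicities over $r$ in general. This is false already for
$r=1$.

\begin{theorem}\label{one root}
For every $n\geq1$, there is a two-dimensional space $V$ whose Wronskian has
exactly one root in the closed upper half-plane, and which contains a polynomial
with real part $(x^2+1)^n$.
\end{theorem}

\begin{proof}
Let $d=2n$, $\phi_0=x+i/x$, and
$$
\phi=\phi_0+\ep^2\sum_{j=1}^{d-2}\frac{\phi_0'(j)}{x-j}\,,\qquad
f=x\prod_{j=1}^{d-2}(x-j)\,,\qquad g=f\phi\,.
$$
The polynomial $\Wr(f,g)=f^2\phi'$ has degree $2d-2$. For small $\ep>0$, two of
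its roots are close to $\pm e^{i\pi/4}$. The others are
$$
j\pm\ep-\frac{\ep^2\phi_0''(j)}{2\phi_0'(j)}+O(\ep^3)\,,\qquad j=1,\dots,d-2\,.
$$
They lie in the open lower half-plane, since $\phi_0''(j)/\phi_0'(j)$ has
imaginary part $2j/(j^4+1)$.

The Wronskian of two polynomials of degree at most $d$ has degree at most
$2d-2$. Hence the roots move only slightly if $f$ is replaced by
$f+i\eta(x^2+1)^n$ with small $\eta>0$. This polynomial and $g$ span the
required space.
\end{proof}

\subsection{The conjugation operator need not be a contraction}
By Theorem \ref{general}, the operator $A_z^2$ has no real eigenvalues greater
than $1$. One might expect that its whole spectrum lies in the closed unit disc.

\begin{theorem}
Consider spaces $V$ whose Wronskian has no roots in $\HH$, and points
$z\in\HH$. If $r\leq1$, then the spectrum of $A_z^2$ lies in the closed unit
disc. For some $r$, $V$ and $z$, it does not.
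\end{theorem}

\begin{proof}
We have $\det A_z^2=|W^*(z)/W(z)|^2\leq1$, which settles the case $r=0$. Let
$r=1$. If an eigenvalue is non-real, then the two eigenvalues have equal moduli.
By Lemma \ref{nonneg}, the same holds if an eigenvalue is negative. Nonnegative
eigenvalues do not exceed $1$ by Theorem \ref{general}. This proves the first
statement. We construct the counterexample in four steps.

\medskip
{\it Step 1. The space.}
Take integers $0\leq n_1<\dots<n_N\leq d$ with $n_j\equiv j-1$ and
$d\equiv N-1$ modulo $2$. The remaining integers in $[0,d]$ split into pairs
$\{l_p,l_p+1\}$, $p=1,\dots,c$. Let $V$ be spanned by the monomials $x^{n_j}$
and the binomials $x^{l_p}(x+i\beta^p)$, where $\beta>0$. Then $2k=d+N+1$, and
$V_0$ is spanned by the monomials $x^{n_j}$.

By multilinearity, $W(it)$ is a monomial times $\sum_{q=0}^c\sigma_qt^{c-q}$,
where $\sigma_q$ is positive and has order $\beta^{c+(c-1)+\dots+(c-q+1)}$ as
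$\beta\to\infty$. Since $\sigma_q^2/(\sigma_{q-1}\sigma_{q+1})\to\infty$, this
sum has $c$ negative roots for large $\beta$. For such $\beta$, the polynomial
$W$ has no roots in $\HH$.

\medskip
{\it Step 2. The perturbation.}
Fix $z\in\HH$ and write $A=A_z$. For $\deg f\leq d$ and a real polynomial $\psi$
of degree less than $N$, set
$$
\langle f,\psi\rangle\ =\ \int_\R\frac{f(t)\psi(t)}{|t-z|^{2k}}\,dt\ =\
2\pi i\,\Res_{x=z}\frac{f\psi}{(x-z)^k(x-\bar z)^k}\,.
$$
The residue depends only on the congruence class of $f$ at $z$. Hence
$\langle Af,\psi\rangle=\ol{\langle f,\psi\rangle}$ for $f\in V$.

Take real $t_1,\dots,t_N$ and positive $\tau_1,\dots,\tau_N$. Put
$h=\prod_p(x-t_p+i\ep\tau_p)$ and $v=\sum_p\tau_p/(x-t_p)$. For $\ep>0$, the
Wronskian $h^kW$ of $hV$ has no roots in $\HH$. Define $U:V\to V$ by
$Uf\equiv_zvf$. Since $h^*/h=1-2i\ep v+O(\ep^2)$ near $z$, the square of the
conjugation operator of $hV$, transferred to $V$, is
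$$
A^2-\ep T+O(\ep^2)\,,\qquad T=2i\,(UA^2-AUA)\,.
$$
For real $f\in V_0$, the residue theorem gives
$$
\langle Tf,\psi\rangle=-4\Im\langle Uf,\psi\rangle
=\sum_p\frac{4\pi\tau_p}{|t_p-z|^{2k}}\,f(t_p)\psi(t_p)\,.
$$
By part (iii) of Theorem \ref{general}, we have $V=V_0\oplus(1-A^2)V$, and $V_0$
is the generalized eigenspace of $A^2$ with eigenvalue $1$. The functionals
$\langle\cdot,\psi\rangle$ vanish on the second summand. Suppose that the
pairing is nondegenerate on $V_0$. Then first order perturbation theory gives
eigenvalues $1-\ep\mu+o(\ep)$, where $\mu$ runs over the roots of
$$
\det\bigl(\langle Tx^{n_j},x^l\rangle-\mu\langle x^{n_j},x^l\rangle\bigr)
_{1\leq j\leq N,\ 0\leq l<N}\,.
$$
So we need a root with $\Re\mu<0$.

Take $z=1+i\sqrt{2k}$ and let $d\to\infty$. Then $(2k)^k|t-z|^{-2k}$ decreases to
$e^{-(t-1)^2/2}$. Let $I_n=(2\pi)^{-1/2}\int t^ne^{-(t-1)^2/2}dt$. It suffices to
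find $n_j$, $t_p$ and positive $\rho_p$ such that the matrix $(I_{n_j+l})$ is
invertible and the equation
\begin{equation}\label{pencil}
\det\Bigl(\sum_p\rho_p\,t_p^{\,n_j+l}-\mu\,I_{n_j+l}\Bigr)\ =\ 0
\end{equation}
has a root with negative real part.

\medskip
{\it Step 3. The limit matrix.}
We have $I_0=I_1=1$ and $I_{n+1}=I_n+nI_{n-1}$. By induction,
$\sqrt n\leq I_n/I_{n-1}\leq\sqrt n+1$. Hence
$(n/e)^{n/2}\leq I_n\leq(\sqrt n+1)^n$.

Fix $N$ and let an even integer $R$ tend to infinity. Put $n_j=R^{2j}+j-1$ and
$t_p=\frac35R^{p+1}$. Introduce the matrices
$$
F_{jp}=\frac{t_p^{\,n_j}}{I_{n_j}}\,,\qquad Y_{pl}=t_p^{\,l}\,,\qquad
M_{jl}=\frac{I_{n_j+l}}{I_{n_j}}=R^{jl}(1+o(1))\,.
$$
For large $R$, we have $F_{pp}\geq(R/2)^{n_p}$. Moreover,
$F_{jp}\leq(3\sqrt e/5)^{n_j}$ for $j>p$, and $F_{jp}\leq R^{(N+1)n_j}$ for
$j<p$. Since $3\sqrt e/5<1$, it follows that $F\diag(F_{pp})^{-1}=1+E$, where
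$E$ tends to zero faster than any power of $R$.

Consider a Vandermonde determinant of size $N$ whose nodes are positive and have
consecutive ratios at least $5/3$. It is comparable with its largest term.
Hence multiplying its entries by factors $1+o(1)$ multiplies it by $1+o(1)$.
This shows that $M$ is invertible for large $R$, and Cramer's rule gives
$$
(YM^{-1})_{pj}=\frac{\omega(t_p)}{(t_p-R^j)\,\omega'(R^j)}\,(1+o(1))\,,\qquad
\omega(x)=\prod_{j=1}^N(x-R^j)\,.
$$
Thus $YM^{-1}=\Lambda_1(B_N+o(1))\Lambda_2$, where
$\Lambda_1=\diag(\omega(t_p)/t_p)$, $\Lambda_2=\diag(1/\omega'(R^j))$, and
$$
(B_N)_{pj}\ =\ \lim_{R\to\infty}\frac{t_p}{t_p-R^j}\ =\
\begin{cases}1,&j\leq p,\\ -3/2,&j=p+1,\\ 0,&j>p+1.\end{cases}
$$
The diagonal entries of $\Lambda_1\Lambda_2$ are positive, because
$R^p<t_p<R^{p+1}$. Choose
$\diag(\rho_p)=\diag(F_{pp})^{-1}(\Lambda_1\Lambda_2)^{-1}$. The roots of
\eqref{pencil} are the eigenvalues of $YM^{-1}F\diag(\rho_p)$. This matrix is
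similar to $(B_N+o(1))(1+\Lambda_2E\Lambda_2^{-1})$, which tends to $B_N$.

\medskip
{\it Step 4. The spectrum of $B_N$.}
It remains to show that $P_N(\nu)=\det(\nu+B_N)$ has a root in the half-plane
$\Re\nu>0$ for some $N$. Expansion along the last row leads to
$$
P_N=(\nu+\tfrac52)\,P_{N-1}-\tfrac32\,\nu\,P_{N-2}\,,\qquad
P_0=1\,,\quad P_1=\nu+1\,.
$$
For $\nu>0$, the characteristic roots of this recurrence satisfy
$0<\la_-<\nu<\la_+$. In particular $P_1\neq\la_-$, so
$$
P_N^{1/N}\ \to\ \la_+=\tfrac12\Bigl(\nu+\tfrac52+\sqrt{\nu^2-\nu+25/4}\,\Bigr).
$$
Suppose that no $P_N$ vanishes in the half-plane $\Re\nu>0$. Then the functions
$P_N^{1/N}$ are holomorphic there, and they are locally uniformly bounded by the
recurrence. By Vitali's theorem, $\la_+$ extends holomorphically to the
half-plane. This is impossible, since $\nu^2-\nu+25/4$ has the simple roots
$\frac12\pm i\sqrt6$.
\end{proof}

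\begin{thebibliography}{MTV2}

\bibitem[DW]{DW} P. Dimakis and R. Wentworth,
{\it Discreteness of real $\mathrm{SL}_n$-opers}, arXiv:2610.07453.

\bibitem[EG]{EG} A. Eremenko and A. Gabrielov,
{\it Rational functions with real critical points and the B. and M. Shapiro
conjecture in real enumerative geometry}, Ann. of Math. {\bf155} (2002),
105--129.

\bibitem[FLPP]{FLPP} D. Ferus, K. Leschke, F. Pedit and U. Pinkall,
{\it Quaternionic holomorphic geometry: Pl\"ucker formula, Dirac eigenvalue
estimates and energy estimates of harmonic $2$-tori}, Invent. Math. {\bf146}
(2001), 507--593.

\bibitem[KMT]{KMT} S. N. Karp, E. Mukhin and V. Tarasov,
{\it Positivity and universal Pl\"ucker coordinates for spaces of
quasi-exponentials}, preprint, 2024.

\bibitem[KP]{KP} S. N. Karp and K. Purbhoo,
{\it Universal Pl\"ucker coordinates for the Wronski map and positivity in real
Schubert calculus}, arXiv:2309.04645.

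\bibitem[LP]{LP} J. Levinson and K. Purbhoo,
{\it A topological proof of the Shapiro--Shapiro conjecture}, Invent. Math.
{\bf226} (2021), 521--578.

\bibitem[MT]{MT} E. Mukhin and V. Tarasov,
{\it Lower bounds for numbers of real solutions in problems of Schubert
calculus}, Acta Math. {\bf217} (2016), 177--193.

\bibitem[MTV1]{MTV1} E. Mukhin, V. Tarasov and A. Varchenko,
{\it The B. and M. Shapiro conjecture in real algebraic geometry and the Bethe
ansatz}, Ann. of Math. {\bf170} (2009), 863--881.

\bibitem[MTV2]{MTV2} E. Mukhin, V. Tarasov and A. Varchenko,
{\it On reality property of Wronski maps}, Confluentes Math. {\bf1} (2009),
225--247.

\bibitem[N]{N} S. Natanzon,
{\it Check of reality for complex algebraic functions}, arXiv:1401.4915.

\bibitem[RS]{RS} Q. I. Rahman and G. Schmeisser,
{\it Analytic theory of polynomials}, Oxford University Press, 2002.

\end{thebibliography}

\end{document}
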